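# Return Probabilities for Random Walks on Cocompact Lattices of Rank One

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a finitely supported, irreducible and aperiodic probability measure, with spectral radius $1/R$, on a cocompact lattice of a simple Lie group of rank one. It has been conjectured that $\mu^{*n}(e)\sim CR^{-n}n^{-3/2}$, and this is known when $\mu$ is symmetric. It is proved that the conjecture fails for closed real hyperbolic manifolds. In every large dimension there is such a manifold whose fundamental group carries, for each $k$, a measure with $\sum_n n^kR^n\mu^{*n}(e)<+\infty$.

## 1. Introduction

Let $(\xi_i)_{i\ge1}$ be independent random variables in a group $\Gamma$, with a common law $\mu$ whose support is finite and generates $\Gamma$ as a semigroup. The random walk $x\xi_1\cdots\xi_n$ has transition probabilities $p_n(x,y)=\mu^{*n}(x^{-1}y)$. The generating functions
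$$G_r(x,y)=\sum_{n\ge0}r^np_n(x,y)$$
have a common radius of convergence $R$. The local limit problem asks for the size of $R^np_n(x,y)$ when the walk is aperiodic.

For a walk on the half-line with positive drift, the answer is $n^{-3/2}$. Lalley [L2] proved this when the reflecting zone is finite, and Essifi and Peigné [EP] for the chain $X_{n+1}=|X_n+Y_{n+1}|$. The radial part of an isotropic walk on a tree is a chain of the first kind, and the same exponent recurs in negative curvature. It holds for every $\mu$ on a non-abelian free group [L1], and for compactly supported densities on simple Lie groups of rank one [Bou]. For symmetric $\mu$, Gouëzel and Lalley [GL] proved it on cocompact Fuchsian groups, and Gouëzel [G] on all non-elementary hyperbolic groups.

The introduction of [G] conjectures that cocompact lattices inherit the exponent of the ambient Lie group, and the authors of [GL] expect symmetry to be unnecessary. The key step in both papers is Ancona's inequality at the spectral radius:
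$$G_R(x,z)\le C\,G_R(x,y)\,G_R(y,z)\qquad\text{for $y$ near a geodesic from $x$ to $z$.}\tag{1}$$
In [G] it is proved without symmetry for cocompact Fuchsian groups. Other exponents occur on free products and relatively hyperbolic groups [C, DPT], but they come from parabolic subgroups, and a cocompact lattice has none.

Our main result is the following.

**Theorem 1.1.** *For every large enough $\nu$ there exist a torsion-free cocompact arithmetic lattice $\Gamma<SO_0(\nu,1)$ and a finite set $S$ generating $\Gamma$ as a semigroup, with the following property. For each $k\ge1$ there is an aperiodic probability measure $\mu$ with support $S$ such that:*

1. *$\sum_n n^kR^np_n(x,y)<+\infty$ for all $x,y\in\Gamma$;*
2. *$\sum_n n^{k'}R^np_n(e,e)=+\infty$ for some $k'>k$;*
3. *inequality (1) fails.*

Thus, on one closed hyperbolic manifold group and with one support, $R^np_n$ can decay faster than any prescribed power of $n$. The measures are not symmetric and the dimension is very large. We do not obtain an asymptotic equivalent of $p_n$.

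The idea is to imitate a cusp. Section 2 builds a lattice in which two substitutions are realized by conjugation. Their iterates trace long horocycles, which the walk can follow cheaply in one direction only. We tune the weights so that exactly one family of horocycles has weight of order one at all scales. This family is indexed by a sequence of signs that never repeats itself for long, which prevents a trajectory from combining horocycles of different scales. Sections 3 and 4 estimate all the resulting loops. Section 5 finds the weights by a shooting argument of Ważewski type.

Logarithms are in base $2$ unless indicated.

## 2. Construction of the lattice

### 2.1. Two substitutions

Set $\ell=10^5+1$ and $\mathcal A=\{\mathsf a,\mathsf b\}\times\mathbb Z/q$. The first coordinate of a letter is its *type*. Words on $\mathcal A$ are called *positive*, and $F$ is the free group on $\mathcal A$. We write $U[p,p']$ for the factor of $U$ between positions $p\le p'$, so that $U=U[0,|U|]$.

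To the digit $+$ we attach two patterns of length $\ell$:
$$\mathsf a\mapsto\mathsf a^\ell,\qquad \mathsf b\mapsto(\mathsf{ba})^{19}\mathsf a^{\ell-39}\mathsf b .$$
The second contains $20$ letters $\mathsf b$ and $19$ factors $\mathsf{ab}$. The patterns of the digit $-$ are obtained by exchanging $\mathsf a$ and $\mathsf b$.

Take $q$ large. Attach to each of the four patterns residues $u_1,\dots,u_\ell$, with $u_1=u_\ell=0$, so that the $4(\ell-1)$ differences $u_{i+1}-u_i$ are distinct. If $c_1\cdots c_\ell$ is the pattern of the type $c$ for the digit $d$, put
$$\phi_d(c,u)=(c_1,u+u_1)\cdots(c_\ell,u+u_\ell).$$
These words have two properties.

- **(S1)** $\phi_d(x)$ begins and ends with $x$. Hence $\phi_d$ maps reduced words to reduced words.
- **(S2)** A word of two letters occurs at most once among all the $\phi_d(x)$. Hence the only occurrences of a word $\phi_{d'}(x)$ in a word $\phi_d(z)$, with $z$ positive, are the obvious ones.

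We consider the torsion-free HNN extension
$$\Gamma_0=\langle\,\mathcal A,t_+,t_-\mid t_dxt_d^{-1}=\phi_d(x)\ \text{ for } x\in\mathcal A,\ d=\pm\,\rangle .$$
The *shift* $u\mapsto u+1$ is an automorphism of $\Gamma_0$ fixing $t_\pm$. We put $\Gamma_1=\Gamma_0\rtimes\mathbb Z/q$.

A *label* is a word $v=d\cdots d'$ on the digits. We set $t_v=t_d\cdots t_{d'}$ and $\Phi_v=\phi_d\circ\cdots\circ\phi_{d'}$. The positive word $\Phi_v(x)=t_vxt_v^{-1}$ is a *block* with label $v$.

### 2.2. Two trees

The *height* is the homomorphism $\Gamma_0\to\mathbb Z$ sending $t_\pm$ to $1$ and $\mathcal A$ to $0$. The Bass–Serre tree $\mathcal B$ has the cosets $gF$ as vertices, and $gt_dF$ lies just above $gF$. Monotone paths of $\mathcal B$ are geodesics.

Give each coset of height $h$ its Cayley tree, with edges of length $\ell^h$ oriented by the positive letters. By (S1), the map $gt_du\mapsto g\phi_d(u)$ embeds the tree of $gt_dF$ in that of $gF$, preserving lengths and orientation. Gluing along these embeddings gives an oriented real tree $\mathbb T$ containing all the coset trees. Paths of $\Gamma_0$ project to paths of $\mathbb T$, and the letters $t_d^{\pm1}$ do not move the projection.

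**Fact 2.1.** *A positively oriented path of $\mathbb T$ is a geodesic. A segment common to two coset trees lies in the tree of every coset between them in $\mathcal B$. The trees of two distinct cosets just above $c$ share no path of four edges of $c$.*

*Proof.* The first two claims are immediate. A common path of four edges contains two consecutive edges lying inside a single word $\phi_d(x)$ for each of the two cosets. By (S2) these two occurrences coincide, and so do the cosets. □

### 2.3. An embedding in a Coxeter group

Let
$$W=\langle s_0,\dots,s_\nu\mid s_i^2,\ (s_is_j)^4\ \text{ for } i\ne j\rangle ,$$
on which the symmetric group $\mathfrak S_{\nu+1}$ acts. We use the following theorem of Agol [A], with [HW]. A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually compact special, and its quasiconvex subgroups are separable.

The classes of edges used below are those of Haglund's even walls [H]. For related realizations of polygonal complexes in hyperbolic spaces, see [K].

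**Proposition 2.2.** *For all large $\nu$, there is an injective homomorphism $\Gamma_1\to W\rtimes\mathfrak S_{\nu+1}$ which is a quasi-isometric embedding.*

*Proof. Step 1: a complex of octagons.* A relator disc has $\ell+3=6h+2$ vertices. Number them cyclically from $0$, so that $[0,1]$ is the side $t_d$ adjacent to the first letter of $\phi_d(x)$. Cut the disc into octagons by the chords $[1,8],[0,13],[0,19],\dots,[0,6h-5]$.

Before cutting, the link of the vertex of the presentation complex is a simple graph, by (S1) and (S2). It is tripartite: its parts are the ends of the $t_d$, the initial ends of letters and the terminal ends of letters. Every triangle uses a corner numbered $0$ or $1$, and these corners have been subdivided. So the new link has girth at least $4$.

The universal cover $X$, made of regular right-angled hyperbolic octagons, is therefore CAT($-1$). Its subdivision into squares is CAT(0). Hence $\Gamma_1$ is hyperbolic and Agol's theorem applies to it.

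Two consecutive edges lie on at most one face, so $X$ is a $C'(1/6)$ complex. By Greendlinger's lemma [MW], a simple closed path of $X$ satisfies one of the following:

- it bounds a face;
- it bounds a ladder of faces whose two end faces each have seven edges on the path;
- it contains three edge-disjoint subpaths of five edges, each lying on a face.

Call a path *taut* if it is reduced and has no five consecutive edges on one face. The trichotomy has two consequences.

(a) No simple closed path consists of a taut path and at most two further edges. Indeed, a subpath of five edges on a face must contain one of the further edges, or pass through the closing vertex if there is none. So there are at most two such disjoint subpaths. If there are two, each contains one further edge, at its end, and so has at most five edges. A single face is impossible too.

(b) A geodesic stays at bounded distance from any taut path with the same endpoints. Indeed, each simple bigon that they form bounds a face or a ladder joining its two corners.

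*Step 2: classes of edges.* Consider the equivalence relation on edges generated by being at even distance along a face. Let $f\ne f'$ be equivalent. Choose a shortest chain $f=f_0,\dots,f_r=f'$, in which $f_{i-1}$ and $f_i$ are at even distance on a face $O_i$. Then $O_i\neq O_{i+1}$.

Start at either endpoint of $f_0$. For $i=1,\dots,r$, go along $O_i$ by the shortest way to an endpoint of $f_i$. The $i$-th portion has one, two or three edges and does not contain $f_i$. The next portion begins either with $f_i$, or with the neighbour of $f_i$ in $O_{i+1}$. In the second case the two edges at the junction are distinct and lie on no common face, because the link has girth at least $4$. So the resulting path $\alpha$ is taut.

By (b), each class is quasiconvex. Its stabilizer acts cocompactly on it, so this stabilizer is quasiconvex, hence separable.

Suppose that $f$ and $f'$ share a vertex, or are joined by a third edge $g$. Start $\alpha$ at that vertex, or at the end of $g$ on $f$. Then $\alpha$ can be closed up using only $f'$ and $g$. By (a), $\alpha$ is the reverse of this closing path. Since $\alpha$ is nonempty and does not end with $f'$, we get $\alpha=g$ and $r=1$. We have proved:

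(∗) Distinct equivalent edges share no vertex. If a third edge joins them, the three edges lie on one face.

*Step 3: a colouring.* There are finitely many orbits of pairs $(f,f')$ of inequivalent edges that share a vertex or are joined by an edge. For each pair, the set of $\gamma\in\Gamma_1$ such that $\gamma f'$ is equivalent to $f$ is a finite union of cosets of a separable subgroup, and it does not contain $e$. Choose a normal subgroup of finite index missing these sets. Colour each edge by the orbit of its class under this subgroup, and name the colours $0,1,\dots$.

The group $\Gamma_1$ permutes the colours, through a homomorphism $\pi$. By (∗), the edges at a vertex have distinct colours, each face alternates between two colours, and every path coloured $i,j,i,j$ is half the boundary of a face.

Reading colours from a base vertex $o$ therefore defines a map $D$ from the vertices of $X$ to $W$. The map $\gamma\mapsto(D(\gamma o),\pi(\gamma))$ is a homomorphism.

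By Tits' theorem [D], a non-reduced word of $W$ can be turned, by braid moves, into a word with two equal consecutive letters. Here a braid move pushes a path across a face, and two equal consecutive letters form a backtrack. So geodesics read reduced words, and $D$ is isometric. Finally, the stabilizer $\mathbb Z/q$ of $o$ acts faithfully on the colours at $o$, which gives injectivity. □

### 2.4. The lattice

**Proposition 2.3.** *For all large $\nu$, there is a torsion-free cocompact arithmetic lattice $\Gamma<SO_0(\nu,1)$ which contains $\Gamma_0$ as a malnormal quasiconvex subgroup, and to which the shift extends as an automorphism of finite order.*

*Proof.* The Gram matrix of $W$ has $1$ on the diagonal and $-\sqrt2/2$ elsewhere. It has signature $(\nu,1)$, and its Galois conjugate is positive definite. Its isometries with entries in $\mathbb Z[\sqrt2]$ therefore give a cocompact arithmetic lattice $\Lambda$ of $\mathbb H^\nu$, which contains $W\rtimes\mathfrak S_{\nu+1}$.

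The reflection group $W$ has a finite-sided fundamental polyhedron, and $\Lambda$ has no parabolic element. So $W$ is convex cocompact, and $\Gamma_1$ embeds in $\Lambda$ as a quasiconvex subgroup. Multiplying the orientation-reversing elements of $\Gamma_1$ by the transposition of two unused colours, we may assume that it preserves orientation.

Quasiconvex subgroups of $\Lambda$ are separable [BHW]. Only finitely many double cosets $\Gamma_0g\Gamma_0$ have $\Gamma_0\cap g\Gamma_0g^{-1}$ infinite [GMRS]. Some subgroup of finite index contains $\Gamma_0$ and misses all of these except $\Gamma_0$ itself. In it, $\Gamma_0$ is malnormal.

Virtually compact special groups are good in the sense of Serre [S]. Since $\Gamma_0$ has cohomological dimension $2$, its profinite completion is torsion-free. By separability of the finite-index subgroups of $\Gamma_0$, this completion is the closure of $\Gamma_0$ in $\widehat\Lambda$. The $\widehat\Lambda$-conjugates of the nontrivial torsion elements of $\Lambda$ form a compact set disjoint from this closure. So $\Gamma_0$ lies in a torsion-free subgroup of finite index.

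Intersect these two subgroups, their conjugates under $\mathbb Z/q$, and $SO_0(\nu,1)$. □

We fix $\Gamma$. We also fix a finite, symmetric, shift-invariant set $Y\subset\Gamma\setminus\Gamma_0$ which generates $\Gamma$ together with $\Gamma_0$.

**Fact 2.4.** *Consider a closed path with steps in $\Gamma_0\cup Y$, of which $N\ge1$ are in $Y$. The $N$ subpaths between consecutive $Y$-steps, possibly empty, can be partitioned into families with the following property. The members of each family, in their cyclic order, are joined into a closed path by words in the generators of $\Gamma_0$. The total length of all these words is at most $CN$.*

*Proof.* The group $\Gamma$ is hyperbolic relative to $\Gamma_0$ [Bow]. If the subpaths lie in distinct cosets of $\Gamma_0$, the word lengths of their displacements add up to at most $CN$, by Osin's lemma on isolated components [O, Lemma 2.27]. Each subpath is then a family.

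Otherwise write the path as $p\,\alpha\,p'\beta$, with $p$ and $p'$ in one coset. Close $\alpha$ and $\beta$ by one step of $\Gamma_0$ each, and apply induction on $N$ to both. Then unite the families of the two new steps, replacing these steps by $p$ and $p'$. □

## 3. Decomposition of the trajectories

### 3.1. Weights and critical words

Let $\theta=(\theta_{\mathsf a},\theta_{\mathsf b})\in\mathbb R^2$ and $\varepsilon>0$. The set $S$ consists of the following steps.

- The *cheap* steps are the letters $x$, with weight $\omega(x)=2^{\theta_c}$ if $x$ has type $c$, and the words $xy$ of type $\mathsf{ab}$, with weight $\omega(xy)=\omega(x)\omega(y)$.
- The *expensive* steps are the inverses of letters, the $t_d^{\pm1}$ and the elements of $Y$. Each has weight $\varepsilon$.

The weight $\omega(\gamma)$ of a path is the product of the weights of its steps, and $|\gamma|$ is the number of steps. Let $G(g)$ be the total weight of the paths from $e$ to $g$.

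Let $d_j=+$ if $j$ is a perfect square, and $d_j=-$ otherwise. We identify the digits with $\pm1$ and put $v_j=d_1\cdots d_j$ and $\Phi_j=\Phi_{v_j}$. The gap between two consecutive signs $+$ determines their position. Therefore:

**(NR)** If a word of length $r$ occurs in $(d_i)$ at two different places, one of them among the first $j$ terms, then $r\le4\sqrt j$.

Fix an integer $J\ge0$. No constant below depends on $J$, $\theta$ or $\varepsilon$, unless stated otherwise. The labels $v_0,\dots,v_J$ are called *critical*. The *defect* of a label $v$ is $|v|$ minus the length of its longest critical prefix.

Let $\mathcal C_J$ be the set of factors of the words $\Phi_j(V)$ with $j\le J$, $V$ positive and $|V|\le1001$. Put $\mathcal C=\bigcup_J\mathcal C_J$ and $\langle w\rangle=2+|w|$. A nonempty $w\in\mathcal C_J$ can be written
$$w=V_0\,\Phi_1(V_1)\cdots\Phi_i(V_i)\cdots\Phi_1(V_1')\,V_0',\tag{2}$$
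with $i\le J$, $\ell^i\le|w|$, and positive words $V_h,V_h'$ of length at most $2\ell$.

A *detour* of $w\in\mathcal C$ is a path from $e$ to $w$ which contains an expensive step and visits no proper nonempty prefix of $w$. The detours of the empty word are the nontrivial loops.

### 3.2. Parses and runs

A *parse* is a word in the letters of $\mathcal A$ and the $t_d^{\pm1}$, in which the latter form a system of nonempty brackets $t_d\cdots t_d^{-1}$. Its *value* in $\Gamma_0$ is a positive word $U$.

A pair of brackets with its content is a *segment*. The label of a letter or segment lists the digits of the brackets around it, from the outside inwards, including the segment's own. A segment with label $v$ occupies an interval of $U$, which is filled by blocks with label $v$. A parse is *reduced* if it has no factor $\phi_d(x)$ or $t_d^{-1}t_d$.

**Lemma 3.1.** *In a reduced parse with value $U$, let $\sigma$ be a segment with label $v$, ending at position $\beta$. If $U[\beta,\beta_1]$ is a prefix of $\Phi_v(z)$ for some positive word $z$, then no segment lies inside $[\beta,\beta_1]$.*

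*Proof.* Suppose that $\sigma_1$ does. Take the smallest segment containing $\sigma$ and $\sigma_1$, or the whole parse if there is none, and let $u$ be its label. Let $\sigma^+$ be its maximal proper subsegment containing $\sigma$, with label $ud$.

After $\sigma^+$ the parse reads a positive word $s$ and opens a bracket $t_{d'}$. The first block $\Phi_u(\phi_{d'}(x))$ of this new segment ends no later than $\beta_1$. The end of $\sigma^+$ is separated from $\beta$ by whole blocks with label $ud$. Hence $s\,\phi_{d'}(x)$ is a prefix of $\phi_d(z')$ for some positive $z'$.

By (S2), $d'=d$ and $s$ is a product of words $\phi_d(y)$. Whether or not $s$ is empty, the parse is not reduced. □

A *run* is a path from some $g$ to $gU$, equipped with a parse of $U$, which can be cut into pieces from $gU[0,p]$ to $gU[0,p']$ with $p\le p'$. Each piece must be a cheap step or a *jump*. A jump is an arbitrary path for which some segment, with critical label $v_j$, $j\ge1$, and interval $[\alpha,\beta]$, satisfies
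$$\alpha+\ell^j/2\le p\le p'\le\beta-\ell^j/2,\qquad p'-p\le1000\,\ell^j.\tag{3}$$
The displacement of a jump lies in $\mathcal C_J$. The *line* of the run is the path from $g$ which reads $U$ letter by letter.

A *description* of a path is a decomposition $\gamma_0s_1\gamma_1\cdots s_N\gamma_N$, where the $s_i$ are expensive steps and the $\gamma_i$ are runs, possibly empty, with parses $\mathsf P_i$. Every path has one. A description is *minimal* if it minimizes first $N$, and then the total length $L$ of the parses.

**Lemma 3.2.** *In a minimal description the parses are reduced. Moreover, let $i<i'$, and let $\sigma$ in $\mathsf P_i$ and $\sigma'$ in $\mathsf P_{i'}$ be segments with the same critical label $v_j$. Then the point where $\sigma$ ends and the point where $\sigma'$ begins do not differ by $\Phi_j(z)$ for any positive $z$ with $|z|<1000$. For a detour, $N\ge1$.*

*Proof.* Replacing $\phi_d(x)$ by $t_dxt_d^{-1}$, or deleting $t_d^{-1}t_d$, shortens a parse and preserves (3). So the parses are reduced.

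Suppose that $\sigma$, $\sigma'$ and $z$ exist. A piece of $\gamma_i$ straddling the end of $\sigma$ is either a cheap step or a jump in a segment strictly containing $\sigma$. So $\gamma_i$ has a cut point at most $1000\,\ell^{j-1}\le\ell^j/2$ before the end of $\sigma$. Likewise $\gamma_{i'}$ has one at most $\ell^j/2$ after the beginning of $\sigma'$.

Form a new parse. Take $\mathsf P_i$ up to the closing bracket of $\sigma$, then $z$, then $\mathsf P_{i'}$ after the opening bracket of $\sigma'$, omitting these two brackets. The subpath between the two cut points is a jump for this parse.

The earlier jumps of $\gamma_i$ and the later jumps of $\gamma_{i'}$ still satisfy (3). Indeed, their segments are either unchanged, or contain $\sigma$ or $\sigma'$ and now extend at least $\ell^j$ past the junction. We have merged $\gamma_i,\dots,\gamma_{i'}$ into one run and decreased $N$, a contradiction.

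Finally, a detour with $N=0$ would be a run containing a jump, so $|w|\ge\ell$. By (3) its first piece is a cheap step, which ends at a proper prefix of $w$. This is excluded. □

### 3.3. The size of a minimal description

Fix an integer $K\ge1$. A segment is *bad* if its defect is at least $K$, and *good* otherwise.

**Proposition 3.3.** *A minimal description of a detour of $w\in\mathcal C$, with $P$ bad segments, satisfies*
$$L\le C_K\,(N+\log\langle w\rangle)+100\,\ell P .$$

*Proof.* By (2), $w$ has a parse of length at most $C\log\langle w\rangle$. Let $\bar w$ be its formal inverse. Apply Fact 2.4 to the closed path $\mathsf P_0s_1\cdots s_N\mathsf P_N\bar w$; if it has no $Y$-step, it is a single family.

Each family gives a word equal to $e$ in $\Gamma_0$. This word consists of some of the parses, in their original order, and of *extra letters*. Let $N'$ be the number of its parses plus the number of its extra letters. The numbers $N'$ add up to at most $C(N+\log\langle w\rangle)$.

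We may therefore treat one such word. Suppose its parses contain $T$ brackets $t_d^{\pm1}$, $H$ letters of $\mathcal A$ and $P$ bad segments. Put $m=T+N'$.

*Step 1: counting cells.* Take a van Kampen diagram of minimal area for the presentation of $\Gamma_0$, with boundary read counterclockwise. Each cell has a top edge $x$ and a lower side $\phi_d(x)$. The cells form $t$-corridors, and both sides of a corridor carry reduced words.

There is no annular corridor, since an innermost one would give a relation in $F$. So the edges labelled by $\mathcal A$ form a forest. The contour of this forest consists of at most $2m$ reduced words: sides of corridors, extra letters and maximal positive factors of parses. Every leaf is at a junction of two of these words. Cut the forest at these junctions and at its branch points. We get at most $4m$ arcs, and each flank of an arc lies in a single word.

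An arc between two lower sides has at most three edges; otherwise (S2) would give two mirror cells, as in Fact 2.1. An arc between a lower side and the boundary has fewer than $2\ell$ edges, because the parses are reduced.

Call a cell *positive* if it lies to the left of its lower side, and *negative* otherwise. Let $A_+$ and $A_-$ be their numbers. Orientation allows only the following gluings.

- A lower edge of a negative cell meets the top of a negative cell, an extra letter, or the lower side of a positive cell.
- A lower edge of a positive cell meets the top of a positive cell, the boundary, or the lower side of a negative cell.
- A letter of a parse meets the top of a negative cell, an extra letter, or the lower side of a positive cell.

Hence $\ell A_-\le A_-+13m$, $\ \ell A_+\le A_++8\ell m$ and $H\le A_-+m+8\ell m$. This gives
$$A_-\le m/1000,\qquad A_+\le9m,\qquad H\le9\ell m.\tag{4}$$

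*Step 2: sorting the corridors.* The top of a corridor, read from its end $t_d^{-1}$ to its end $t_d$, is a positive word exactly when the corridor has no negative cell. Call such a corridor *backward* if both its ends are in parses and its end $t_d$ comes first in the word.

The two brackets of a segment $\sigma$ cannot both be ends of backward corridors. A single corridor joining them has negative cells. Two distinct backward corridors would cross unless one of them ended strictly inside $\sigma$, and this is impossible because the brackets inside $\sigma$ are at a greater height. So $T$ is at most four times the number of non-backward corridors.

Call a corridor *regular* if it has fewer than $1000$ cells, all positive, and joins the closing bracket of a good segment to a later opening bracket of a good segment. By (4),
$$T\le4\,\big(N'+m/100+2P+\#\{\text{regular corridors}\}\big).\tag{5}$$

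*Step 3: regular corridors.* Consider a regular corridor from $\sigma$ in $\mathsf P_i$ to $\sigma'$ in $\mathsf P_{i'}$. Let $v,v'$ be the labels of these segments and $z$ the top word. Let $U$ be the value of $\mathsf P_i$ and $\beta$ the end of $\sigma$. In $\mathbb T$, the geodesic from the end of $\sigma$ to the beginning of $\sigma'$ is the path labelled $\Phi_v(z)$ in the coset of $\gamma_i$.

If $i=i'$, the two segments start from the same coset and lie below the same one, so $v=v'$. Then $U$ continues after $\beta$ with $\Phi_v(z)$ and the blocks of $\sigma'$. This contradicts Lemma 3.1, so $i<i'$.

For fixed $i<i'$ the regular corridors are nested. Suppose that ours is the outermost, and that another goes from $\sigma_1$ to $\sigma_1'$. Go from the end of $\sigma$ along the line of $\gamma_i$ to the end $\beta_1$ of $\sigma_1$. Continue along the second corridor, and then along the line of $\gamma_{i'}$ to the beginning of $\sigma'$. This path is positively oriented in $\mathbb T$, hence is the geodesic above. So $U[\beta,\beta_1]$ is a prefix of $\Phi_v(z)$. By Lemma 3.1, $\sigma_1$ contains $\sigma$.

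In $\mathcal B$, the second corridor thus lies over an edge of the ascending path $v$ from the coset of $\gamma_i$ to the top of the first corridor. It also lies over an edge of an ascending path from the coset of $\gamma_{i'}$. Ascending paths are geodesics, so this edge belongs to the path $v'$ as well. The number of regular corridors for $(i,i')$ is therefore at most the length $r$ of the longest common suffix of $v$ and $v'$. There are three cases.

- If $v=v'$, then $\sigma_1$ and $\sigma_1'$ have the same label, which is not critical by Lemma 3.2. Since $\sigma$ is good, there are fewer than $K$ corridors.
- If $v\ne v'$ and $|v|=|v'|$, then $r<K$, since both segments are good.
- If $|v|\neq|v'|$, then (NR) gives $r\le K+4\sqrt{\min(T_i,T_{i'})}$, where $T_i$ is the number of brackets in $\mathsf P_i$.

The graph of pairs of parses joined by a corridor is outerplanar, so it can be oriented with out-degree at most $2$. The number of regular corridors is then at most
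$$\sum_i2\big(K+4\sqrt{T_i}\big)\le(2K+800)N'+T/50 .$$
With (5) this gives $T\le C_KN'+10P$. By (4), $T+H\le10\ell m$, and the proposition follows. □

### 3.4. Detours with few expensive steps

**Lemma 3.4.** *There is $c>0$ with the following property. If a minimal description of a detour of $w\in\mathcal C$ has $N\le c\log\langle w\rangle$, then the value of one of its parses contains a block of defect at least $\frac14\log_\ell|w|$.*

*Proof.* Take the family containing $\bar w$, remove $\bar w$, and replace the parses by their values. We get a path of $\Gamma_0$ from $e$ to $w$, made of lines of runs and of at most $N_1=CN$ extra letters.

Put $j=\lfloor\frac12\log_\ell|w|\rfloor$. Since $N\ge1$, a small $c$ ensures that $|w|$ is large and that $N_1\le j/10$. The extra letters have total length at most $N_1\ell^{N_1}\le|w|^{1/4}$ in $\mathbb T$.

Let $I$ be the geodesic of $\mathbb T$ from $e$ to $w$. Almost every point outside $I$ is crossed equally often in both directions. So the lines have total length at most $|w|^{1/4}$ outside $I$. They also cover $I$ except for a length at most $|w|^{1/4}$. Hence one of them meets $I$ in a segment $I'$ of length at least $|w|^{3/4}$.

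Suppose that this run lies in the coset $F$. The detour visits no interior point of $I$, so a single jump spans $I'$. By (3), the line continues outside $I$ for a length at least $|I'|/2000>|w|^{1/4}$, which is impossible.

So the run lies in a coset $c'\ne F$, at distance at most $N_1$ from $F$ in $\mathcal B$. The segment $I'$ contains a block $\Phi_j(x)$ of $w$. This block is an edge of a coset lying above $F$ along the label $v_j$.

The geodesic of $\mathcal B$ from this coset to $c'$ first descends to a height $h\le N_1$, and then stays within distance $N_1$ of $F$. By Fact 2.1 it never turns upwards, because all its cosets contain a segment of length $\ell^j$. So the line contains a block $\Phi_v(x)$, where
$$v=u\,d_{h+1}\cdots d_j,\qquad |u|\le N_1,\qquad u\ne v_h .$$

If $|u|=h$, then $v$ departs from $(d_i)$ within $u$. Otherwise it agrees with $(d_i)$ for at most $r$ digits after $u$, where $r\le4\sqrt{N_1+r}$ by (NR). This forces $r\le N_1+32$. In both cases the defect is at least $j-2N_1-32\ge\frac14\log_\ell|w|$. □

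## 4. A factorization along positive words and its applications

### 4.1. Introduction and notations

Suppose that $G(e)<+\infty$. Then $G$ is finite everywhere, and cutting paths at a first passage gives
$$G(g)\,G(g')\le G(e)\,G(gg').\tag{6}$$
The shift preserves the weights, so we may define
$$E_j(c)=\log G(\Phi_j(x))\quad\text{for $x$ of type $c$},\qquad y_j=E_j(\mathsf a)-E_j(\mathsf b),\qquad M_j=\max_cE_j(c).$$

**Fact 4.1.** *For all $j$, $\ \min_cE_j(c)\le\log G(e)$.*

*Proof.* Otherwise (6) shows that $G(\Phi_{j+r}(x))$ grows doubly exponentially in $r$. But $\Phi_{j+r}(x)^{-1}$ is a product of $2(j+r)+1$ expensive steps, so $G(\Phi_{j+r}(x))\le G(e)\,\varepsilon^{-2(j+r)-1}$. □

By (2) and (6), there is a constant $\kappa$ such that
$$G(e)\le2\ \text{ and }\ E_j\ge-7\ell\ \ (j\le J)\quad\Longrightarrow\quad G(w)\ge\langle w\rangle^{-\kappa}\ \ (w\in\mathcal C_J).\tag{7}$$
Put $B=2\kappa+3$. Fix the integer $k\ge1$ of the theorem and a small $\delta\in(0,1)$. Let
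$$\Pi(w)=\sum_{\gamma\text{ detour of }w}|\gamma|^k\omega(\gamma),\qquad \Theta=\big\{\theta:\ \Pi(w)\le\delta\langle w\rangle^{-B}\text{ for all }w\in\mathcal C\big\}.$$
The set $\Theta$ depends on $\varepsilon$. It is closed, and stable under decreasing either coordinate. On $\Theta$ we have $G(e)\le1+\delta$.

### 4.2. The factorization

Let $J\ge1$. For a nonempty positive word $U$, let $Z(U)$ be the total weight of the paths from $e$ to $U$ which can be cut into pieces with displacements in $\mathcal C_J$. Put $Z(\emptyset)=1$. Runs are paths of this kind, and $Z=G$ on the nonempty words of $\mathcal C_J$.

By regrouping loops and cutting further, every such path can be cut into at most $|U|$ *irreducible* pieces. An irreducible piece is a cheap step or a detour of a nonempty word of $\mathcal C_J$.

For nonempty $U$ and $V$, put $\chi(U,V)=1$ if the two letters at their junction have type $\mathsf{ab}$, and $\chi(U,V)=0$ otherwise.

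**Proposition 4.2.** *Let $\theta\in\Theta$, and assume $E_j\ge-7\ell$ for $j\le J$. For nonempty positive words $U$ and $V$,*
$$\big|\log Z(UV)-\log Z(U)-\log Z(V)-\chi(U,V)\big|\le C\delta .$$

*Proof.* Among the paths counted by $Z(U)$, consider those having no proper initial part counted by $Z(U)$. Their weight is at least $Z(U)/G(e)$, and concatenating them with other paths is injective. So
$$Z(U)Z(V)\le G(e)\,Z(UV).\tag{8}$$

Conversely, cut a path counted by $Z(UV)$ into irreducible pieces. The paths with a cut at the junction weigh at most $Z(U)Z(V)$. Those which cross the junction by a cheap step of two letters weigh at most $\chi\, Z(U)Z(V)$.

The remaining paths contain a detour of some $w'w''\in\mathcal C_J$, where $U=U'w'$, $V=w''V'$ and $w',w''$ are nonempty. By (8) and (7), their weight is at most
$$\sum_{w',w''}Z(U')\,\Pi(w'w'')\,Z(V')\le4Z(U)Z(V)\sum_{w',w''}\frac{\Pi(w'w'')}{G(w')G(w'')}\le C\delta\,Z(U)Z(V).$$
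This gives the upper bound, and (8) gives the lower bound when $\chi=0$.

If $\chi=1$, write $U=U'x$ and $V=yV'$. By (8),
$$Z(UV)\ge G(e)^{-2}Z(U')\,G(xy)\,Z(V'),\qquad\text{and}\quad G(xy)\ge2\omega(x)\omega(y).$$
Also $2^{-7\ell}\le G(x)\le\omega(x)+\delta$. The junction before $x$ is not of type $\mathsf{ab}$, so the upper bound gives $Z(U)\le(1+C\delta)Z(U')\,\omega(x)$. The same holds for $V$, and the lower bound follows. □

From now on, $\delta$ is so small that this error, multiplied by $\ell$, is at most $1/2$.

### 4.3. The recursion on the scales

Say that $\theta\in\Theta$ is *$J$-admissible* if
$$|y_j-d_{j+1}|\le1/2\quad\text{and}\quad M_j\ge-3\qquad\text{for all }j<J.$$
Say that $\theta$ *dies at $J$* if, in addition, $M_J<-3$.

**Proposition 4.3.** *Let $J\ge1$. If $\theta$ is $J$-admissible, then Proposition 4.2 applies, and for $j<J$,*
$$\big|y_{j+1}-d_{j+1}-20\,(y_j-d_{j+1})\big|\le1.\tag{9}$$
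*If $\theta$ dies at $J$, then*

- **(Z1)** *$\log Z(UV)\le\log Z(U)+\log Z(V)+2$ for all positive $U,V$;*
- **(Z2)** *$\log Z\le3$ on blocks with a critical label, and $\log Z\le-3$ on blocks of defect $1$.*

*Proof.* For $j<J$, admissibility and Fact 4.1 give $-9/2\le E_j\le5/2$. Then (6) gives $E_J\ge-7\ell$, so Proposition 4.2 applies.

By (S1), the junction between $\Phi_j(x)$ and $\Phi_j(y)$ has the type of $xy$. Suppose that $d_{j+1}=+$; the other case is symmetric. Up to errors of at most $1/2$,
$$E_{j+1}(\mathsf a)=\ell E_j(\mathsf a),\qquad E_{j+1}(\mathsf b)=\ell E_j(\mathsf a)-20y_j+19 .$$
Subtracting gives (9). Together with Fact 4.1, these relations also give $\ell E_j(\mathsf a)\le13$.

The word $\phi_-(x)$ has at least $\ell-20$ letters of type $\mathsf b$ and at most $19$ factors of type $\mathsf{ab}$. Since $y_j\ge1/2$,
$$\log Z\big(\Phi_j(\phi_-(x))\big)\le13-(\ell-20)/2+20<-3 .$$
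If $\theta$ dies at $J$, (Z1) follows from Proposition 4.2. The remaining blocks of defect $1$ are the $\Phi_J(\phi_d(x))$, and for them $\log Z\le\ell(-3+2)<-3$. □

### 4.4. A stability property

**Proposition 4.4.** *If $\varepsilon$ is small enough, the following hold.*

1. *Every $\theta$ with $\max(\theta_{\mathsf a},\theta_{\mathsf b})\le-2$ belongs to $\Theta$.*
2. *If $\theta\in\Theta$ dies at some $J\ge0$, then $\theta+(\eta,\eta)\in\Theta$ for some $\eta>0$.*

*Proof.* Since $\theta_c\le E_0(c)$, the case $J=0$ of the second claim follows from the first.

Let $\theta$ die at $J\ge1$, and let $\omega'$ be the weights at $\theta+(\eta,\eta)$, where $\eta\le1/2$. Let $\Pi'_n(w)$ be the sum defining $\Pi(w)$, computed with $\omega'$ and restricted to $|\gamma|\le n$. We prove by induction on $n$ that $\Pi'_n(w)\le\delta\langle w\rangle^{-B}$ for all $w\in\mathcal C$. This is trivial for $n=0$; assume it for $n-1$. The functions $G$ and $Z$ always refer to $\theta$.

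*Step 1: the weight of the runs.* We claim that, for nonempty $U$, the runs with value $U$ and fewer than $n$ steps satisfy
$$\sum_\gamma|\gamma|^k\omega'(\gamma)\le C\,|U|^{k+2}\,2^{\eta'|U|}\,Z(U),\qquad\text{where }\eta'=C\ell^{J+1}\eta.\tag{10}$$

By the induction hypothesis and (7), the irreducible pieces with displacement $w$ and fewer than $n$ steps satisfy
$$\sum_\gamma|\gamma|^k\omega'(\gamma)\le3G(w).\tag{11}$$
Write $\omega'=\omega+\Delta$ on each piece, so that $0\le\Delta(\gamma)\le2\eta|\gamma|\,\omega'(\gamma)$. The total of $\Delta$ over these pieces is at most $6\eta\,G(w)$.

Cut each path into irreducible pieces and expand the product of the factors $\omega+\Delta$. By (8), the terms in which $\Delta$ is carried by $r$ given disjoint intervals of $U$ add up to at most $(24\eta)^rZ(U)$. These intervals have length at most $\ell^{J+1}$. So the total $\omega'$-weight is at most $2^{\eta'|U|}Z(U)$.

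Next, $|\gamma|$ is at most $|U|$ times the length of its longest piece. Sum over the interval of this piece, use (11) for it, and use the bound just proved on each side of it. With (8), this gives (10).

For the first claim of the proposition we take $J=0$ and $\eta=0$. Runs then have no jumps, and we let $Z(U)$ be the weight of the paths from $e$ to $U$ made of cheap steps. In this case $\log Z(U)$ is the sum of the $\theta_c$ over the letters of $U$, plus the number of factors of type $\mathsf{ab}$. So (Z1), (Z2) and (10) hold directly, and the rest of the proof covers both claims.

*Step 2: the weight of a parse.* For a parse of length $L$ and value $U$, let
$$Q=\sum\ell^{f-1},$$
the sum being over its letters of $\mathcal A$ with defect $f\ge1$. By (Z1) and (Z2), a block of defect $f\ge1$ has $\log Z\le-\ell^{f-1}-2$. Hence
$$\log Z(U)\le5L-Q .$$
Any prefix or suffix of $U$ is a product of at most $\ell L$ blocks. So if $U$ contains some block of defect $f\ge1$, then also
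$$\log Z(U)\le10\ell L+4-\ell^{f-1}.$$
Finally, $|U|\le\ell^L$ and $|U|\le\ell^{J+1}(L+Q)$. We choose $\eta$, depending on $J$, so that $\eta'\ell^{J+1}\le1/4$.

*Step 3: summation.* Choose a minimal description for each detour of $w$ with at most $n$ steps. Since $N\ge1$, its runs have fewer than $n$ steps. Moreover $|\gamma|\le(2N+1)\prod_i\max(1,|\gamma_i|)$.

Fix the steps $s_i$ and the parses $\mathsf P_i$, and let $L$ and $Q$ now denote the totals over the parses. Put $Q^*=0$ if $N>c\log\langle w\rangle$, and $Q^*=|w|^{1/4}/(2\ell)$ otherwise. In the second case Lemma 3.4 provides a block of large defect, and for its parse we average the two bounds of Step 2. By (10), the corresponding detours contribute at most
$$\varepsilon^N\,2^{C_1(N+L)-Q/4-Q^*}$$
to $\Pi'_n(w)$. There are at most $2^{C_1(N+L)}$ choices of steps and parses with given $N$ and $L$. The constant $C_1$ depends on $k$ but not on $K$.

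Each bad segment contains a letter of defect $f\ge K$, and such a letter lies in at most $f$ bad segments. So $P\le K\ell^{1-K}Q$. Choose $K$ so large that Proposition 3.3 gives
$$Q/4\ge(2C_1+1)\big(L-C_K(N+\log\langle w\rangle)\big).$$
Summing over $L$, we get
$$\Pi'_n(w)\le\langle w\rangle^{C}\sum_{N\ge1}(C\varepsilon)^N\Big(\mathbf 1_{\{N>c\log\langle w\rangle\}}+2^{-|w|^{1/4}/(2\ell)}\Big).$$
The constants do not depend on $J$, $\theta$, $n$ or $w$. For $\varepsilon$ small enough, the right side is at most $C\sqrt\varepsilon\,\langle w\rangle^{-B}\le\delta\langle w\rangle^{-B}$. This completes the induction. □

## 5. The return probabilities: proof of the main theorem

We fix $\varepsilon$ as in Proposition 4.4.

### 5.1. The choice of the weights

**Proposition 5.1.** *Some $\theta\in\Theta$ is $J$-admissible for every $J$.*

*Proof.* Each $G(g)$ is continuous on $\Theta$. Indeed, closing paths into loops and using $\Pi(\emptyset)\le\delta$ shows that, for positive $g$, the paths with more than $n$ steps weigh at most $C_g/n$ uniformly on $\Theta$. Here $C_g$ depends on $\varepsilon$.

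For $y\in[0,2]$, let $\theta(y)$ be the highest point of $\Theta$ on the line $\theta_{\mathsf a}-\theta_{\mathsf b}=y$. It exists by Proposition 4.4 and Fact 4.1. It depends continuously on $y$, because $\Theta$ is stable under decreasing either coordinate. At $\theta(y)$, put
$$\tau(y)=\inf\{j\ge0:\ |y_j-d_{j+1}|>1/2\}.$$
By maximality and Proposition 4.4, $\theta(y)$ never dies. Hence $M_j\ge-3$ for all $j\le\tau(y)$. It suffices to find $y$ with $\tau(y)=+\infty$.

Suppose there is none, and let $s(y)$ be the sign of $y_\tau-d_{\tau+1}$, where $\tau=\tau(y)$. We have $\omega(x)\le G(x)\le\omega(x)+\delta$ and $M_0\ge-3$, so $|y_0-y|<1/2$ for small $\delta$. Since $d_1=1$, we get $s(0)=-1$ and $s(2)=1$.

If $j<\tau$ and $|y_j-d_{j+1}|\ge1/4$, then (9) shows that $y_{j+1}-d_{j+2}$ has the same sign and modulus at least $2$. So $|y_j-d_{j+1}|<1/4$ for $j\le\tau-2$. By continuity, $\tau(y')\in\{\tau-1,\tau\}$ for $y'$ near $y$.

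If $\tau(y')=\tau$, then $s(y')=s(y)$ by continuity. If $\tau(y')=\tau-1$, then at $y$ the number $y_{\tau-1}-d_\tau$ has modulus at least $1/4$ and sign $s(y')$. The implication above again gives $s(y')=s(y)$. So $s$ is locally constant on $[0,2]$, a contradiction. □

### 5.2. Proof of Theorem 1.1

Take $\theta$ as in Proposition 5.1. Then $-9/2\le E_j\le5/2$ for all $j$, and Proposition 4.2 holds for all $J$. Since $\theta\in\Theta$,
$$\sum_nn^k\,\omega^{*n}(e)=\Pi(\emptyset)<+\infty.\tag{12}$$

Fix a letter $x$ and put $x_j=\Phi_j(x)$. By Proposition 4.2, each of the $\ell^j+1$ factorizations $x_j=w'w''$ satisfies $G(w')G(w'')\ge G(x_j)/4$. Summing over them, the paths from $e$ to $x_j$ satisfy
$$\sum_\gamma(|\gamma|+1)\,\omega(\gamma)\ge\ell^j\,G(x_j)/4 .$$
Close these paths by the $2j+1$ expensive steps $t_{v_j}x^{-1}t_{v_j}^{-1}$. Jensen's inequality gives, for $k'\ge1$,
$$\sum_nn^{k'}\omega^{*n}(e)\ge(\ell^j/4)^{k'}\,G(x_j)\,\varepsilon^{2j+1}.$$
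If $\ell^{k'}\varepsilon^2>1$, the right side tends to infinity with $j$, so the series diverges. Together with (12), this shows that $\sum_n\omega^{*n}(e)r^n$ has radius of convergence exactly $1$.

Let $\mu=\omega/\omega(S)$. Its support $S$ generates $\Gamma$ as a semigroup. It is aperiodic, because there are loops of lengths $2$ and $3$. We have $R=\omega(S)$ and $R^np_n(e,g)=\omega^{*n}(g)$. This proves assertion 2. Assertion 1 follows from (12) and irreducibility.

For assertion 3, put $z_j=t_{v_j}$, so that $x_j=z_jxz_j^{-1}$. Consider a word for $x_j$ in the generators of $\Gamma_0$, with maximal height $h$. It has at least $2h$ letters $t_d^{\pm1}$. By projection to $\mathbb T$, it has at least $\max(1,\ell^{j-h})$ other letters. So its length is at least $2j+1$, and $z_j$ lies on a geodesic of $\Gamma_0$ from $e$ to $x_j$. Since $\Gamma_0$ is quasiconvex, $z_j$ stays at bounded distance from a geodesic of $\Gamma$ with these endpoints.

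Now $G_R(e,x_j)\ge2^{-9/2}$, whereas
$$G_R(e,z_j)\,G_R(z_j,x_j)\le\varepsilon^{-1}G(z_j)\,G(z_j^{-1})\longrightarrow0,$$
because $\sum_gG(g)G(g^{-1})=\sum_n(n+1)\,\omega^{*n}(e)<+\infty$. Hence (1) fails. □
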